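\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Log}{Log}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Resonances for Free Products]{Fractal Weyl Lower Bounds for Free Products of Kleinian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether the fractal Weyl upper bound for resonances of convex cocompact hyperbolic manifolds is attained. Given an arbitrary non-elementary torsion-free convex cocompact group $\Gamma_0$ and $\eps>0$, we adjoin one free generator to $\Gamma_0$ in a hyperbolic space of higher dimension. The generator depends on four real parameters. For almost every choice of them, the quotient manifold has at least $T^{1+\delta-\eps}$ resonances up to height $T$ in a fixed strip, for arbitrarily large $T$. Here $\delta$ is the dimension of the limit set of the enlarged group. At each large height the bound holds for most parameters. No arithmetic, symmetry or spectral assumption is made on $\Gamma_0$. The proof uses twisted transfer operators at complex values of the parameters, where the dynamics breaks up into polynomially many isolated periodic orbits, and returns to real parameters by subharmonicity.
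\end{abstract}

\maketitle

\section{Introduction and statement of main results}

For a chaotic scattering system, the number of long-lived resonances is expected to grow like a power of the frequency, with an exponent given by the dimension of the trapped set. Upper bounds of this type go back to Sj\"ostrand \cite{Sj} and are now known in great generality. Lower bounds have remained far behind. In this article we prove lower bounds for convex cocompact hyperbolic manifolds which come arbitrarily close to the predicted exponent.

Let $X=\Gamma\backslash\hh^n$ be a convex cocompact hyperbolic manifold of infinite volume, and let $\delta=\delta(X)$ be the Hausdorff dimension of the limit set of $\Gamma$. The resolvent
\[
\big(\Delta_X-s(n-1-s)\big)^{-1}
\]
continues meromorphically from $\Rea s>n-1$ to $\CC$, see \cite{MM}. Its poles, listed with multiplicity, form the resonance set $\mc R(X)$. We consider the counting functions
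\begin{align*}
N_X(\sigma,T)&:=\#\{s\in\mc R(X): \Rea s\ge\sigma,\ 0<\Ima s\le T\},\\
M_X(\sigma,T,H)&:=\#\{s\in\mc R(X): \Rea s\ge\sigma,\ |\Ima s-T|\le H\}.
\end{align*}
For fixed $\sigma$ and $T\to\infty$ they satisfy
\begin{equation}\label{upper}
M_X(\sigma,T,1)=O(T^\delta),\qquad N_X(\sigma,T)=O(T^{1+\delta}).
\end{equation}
The second bound was proved for surfaces by Zworski \cite{Zw}. The first is due to Guillop\'e--Lin--Zworski \cite{GLZ} for Schottky groups and to Datchev--Dyatlov \cite{DD} in general. Improvements for $\sigma>\delta/2$ can be found in \cite{Dy,Cu,So}. The fractal Weyl conjecture \cite{LSZ} predicts that $N_X(\sigma,T)\asymp T^{1+\delta}$ if $\sigma$ is sufficiently negative.

The conjecture follows from the ordinary Weyl law if $\Gamma$ is a cocompact lattice in a standard subgroup $\SO_0(d,1)$, in which case the limit set is a round sphere. For fractal limit sets the following is known.
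\begin{itemize}
\item For surfaces, Guillop\'e--Zworski \cite{GZ} showed that $N_X(\sigma,T)\neq O(T^{1-\eps})$ if $\sigma$ is sufficiently negative in terms of $\eps$.
\item Guillarmou--Naud \cite{GN} in all dimensions, and Jakobson--Naud \cite{JN} for surfaces, found explicit strips with infinitely many resonances.
\item Nonnenmacher--Zworski \cite{NZ} proved a fractal Weyl law for an exactly solvable model, the Walsh-quantized open baker's map.
\end{itemize}
The results on manifolds in this list come from trace formulas, and they do not reach linear growth.

Our main result shows that the dimension of any convex cocompact group becomes visible in the resonance count once a single generator is added.

\begin{thm}\label{thm:main}
Let $\Gamma_0\subseteq\SO_0(d,1)$ be a non-elementary torsion-free convex cocompact group whose limit set has dimension $\delta_0$. Let $\eps>0$, let $k\ge4$ be even, and set
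\[
n:=(d+1)(k+3)+1,\qquad \alpha:=\frac{k}{k+2}\,\delta_0 .
\]
Then there are a ball $U\subseteq\RR^3$ and a real-analytic family of elements $b_p\in\SO_0(n,1)$, $p\in\mc P:=U\times\RR/2\pi\Z$, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item For all $p$, the group $\Gamma_p:=\langle\Gamma_0,b_p\rangle$ is convex cocompact and isomorphic to $\Gamma_0*\Z$, and $X_p:=\Gamma_p\backslash\hh^n$ satisfies $\delta_0\le\delta(X_p)\le\delta_0+\eps$.
\item For each $\eta>0$ there exist $\sigma\in\RR$ and $T_0>0$ such that, for every $T\ge T_0$, each of the bounds
\[
M_{X_p}(\sigma,T,3\log^3T)\ge T^{\alpha-\eps},\qquad N_{X_p}(\sigma,T)\ge T^{1+\alpha-\eps}
\]
holds for all $p\in\mc P$ outside a set of normalized Lebesgue measure at most $\eta$.
\end{enumerate}
\end{thm}

Taking $k$ large gives the following statement on individual manifolds.

\begin{cor}\label{cor:main}
Let $\Gamma_0$ be as in Theorem~\ref{thm:main} and let $\eps>0$. Then the family can be chosen such that for almost every $p$ there exists $\sigma\in\RR$ for which $X=X_p$ satisfies
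\[
\limsup_{T\to\infty}\frac{N_X(\sigma,T)}{T^{1+\delta(X)-\eps}}=\limsup_{T\to\infty}\frac{M_X(\sigma,T,1)}{T^{\delta(X)-\eps}}=\infty .
\]
\end{cor}

Some remarks on the scope of these results are in order.
\begin{itemize}
\item The group $\Gamma_0$ need not be free. It may for instance be quasi-Fuchsian, or have a Sierpi\'nski carpet as its limit set. We use no lower bound for the resonances of $\Gamma_0$ itself. The exponent comes from counting its elements.
\item The manifolds have constant curvature and do not depend on $T$. The operator is the scalar Laplacian, without potential or twist.
\item We do not prove the fractal Weyl conjecture. We lose $\eps$ in the exponent, the dimension $n$ grows as $\eps\to0$, and the exceptional set in Theorem~\ref{thm:main} depends on $T$. We obtain no new bound for surfaces.
\end{itemize}

We describe the idea of the proof. Besides those of $\Gamma_0$, the closed geodesics of $X_p$ correspond to cyclic words $b^{\pm1}w_0b^{\pm1}w_1\cdots$ with $w_j\in\Gamma_0$. The additional dimensions, on which $\Gamma_0$ acts trivially, carry information about $w_j$ across the next $k-1$ letters. When the parameters move into the complex domain in a suitable direction, the terms of the zeta function at height $T$ are strongly damped unless all signs are positive, all $w_j$ have norm about $Q\approx T^{1/(k+2)}$, and
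\begin{equation}\label{rule}
w_{j+k}=w_j^{-1}\qquad\text{for all $j$.}
\end{equation}
The rule \eqref{rule} is deterministic. It leaves about $Q^{k\delta_0}$ isolated periodic orbits, and each of them produces zeros. Subharmonicity then forces a comparable number of zeros at real parameters.

Deducing lower bounds for generic real parameters from one favourable complex parameter is an idea of Christiansen \cite{Ch}. It was applied to manifolds with hyperbolic ends in \cite{BCHP}. Both articles count resonances in large disks. We also use the transfer operators of Ruelle \cite{Ru} and Fried \cite{Fr}, and sub-actions from ergodic optimization, see \cite{Je}.

The article is organized as follows. Section~\ref{sec:prelim} collects background material. In Section~\ref{sec:groups} we construct the groups and their twisted zeta functions. Section~\ref{sec:lengths} studies how the lengths of closed geodesics depend on the parameters. In Section~\ref{sec:zeros} we find zeros at complex parameters, and Section~\ref{sec:proof} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

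\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Convex cocompact groups}
We use the hyperboloid model. Let $W=\RR o\oplus W_0$ be Minkowski space, where $o\in\hh^d$ and $W_0=o^\perp\cong\RR^d$, and let $o^*$ denote the $o$-coordinate. Norms of vectors and matrices are Euclidean. For $w\in\Gamma_0$ we set
\[
\br w:=o^*(wo)=\cosh \operatorname{dist}(o,wo).
\]
Then $\br{w^{-1}}=\br w$, and $\|\Lambda^2w\|=\|w\|\le2\br w$. Since $\Gamma_0$ is discrete and torsion-free,
\begin{equation}\label{gap}
\br w-1\gg\br w\qquad\text{for } w\ne1 .
\end{equation}
By \cite{Su,Co} we have
\begin{equation}\label{count}
\#\{w\in\Gamma_0:\br w\le R\}\asymp R^{\delta_0}\qquad(R\ge1).
\end{equation}
A finitely generated group of isometries is convex cocompact if and only if its orbit map is a quasi-isometric embedding. In this case $\delta$ equals the abscissa of convergence of its Poincar\'e series.

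\subsection{Zeta functions}
Let $\Gamma\subseteq\SO_0(n,1)$ be torsion-free, convex cocompact and of infinite covolume. For $\gamma\neq1$ let $\ell_\gamma$ be the translation length, $O_\gamma\in\SO(n-1)$ the rotational part, and $m_\gamma$ the largest integer such that $\gamma$ is an $m_\gamma$-th power. For $\Rea s>\delta$ the Selberg zeta function is
\[
Z_\Gamma(s)=\exp\Big(-\sum_{[\gamma]\ne1}\frac{e^{-s\ell_\gamma}}{m_\gamma\det(1-e^{-\ell_\gamma}O_\gamma)}\Big),
\]
where the sum runs over conjugacy classes. We use the following facts, see \cite{Fr,PP,BO,BP}:

\emph{The function $Z_\Gamma$ is a quotient of entire functions of finite order. It has no poles in $\{\Ima s>0\}$, and its zeros in this half plane are the resonances of $\Gamma\backslash\hh^n$, with multiplicities.}

It is convenient to let $\Gamma$ act on projective space instead of the boundary sphere. The derivative of $\gamma$ at its attracting fixed point then has the additional eigenvalue $e^{-2\ell_\gamma}$. For a unitary character $\varrho$ of $\Gamma$ we therefore define
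\begin{equation}\label{defY}
Y_\Gamma(s,\varrho):=\exp\Big(-\sum_{[\gamma]\ne1}\frac{\varrho(\gamma)e^{-s\ell_\gamma}}{m_\gamma(1-e^{-2\ell_\gamma})\det(1-e^{-\ell_\gamma}O_\gamma)}\Big).
\end{equation}
Then $Y_\Gamma(s):=Y_\Gamma(s,1)=\prod_{j\ge0}Z_\Gamma(s+2j)$. Hence $Y_\Gamma$ is holomorphic in $\{\Ima s>0\}$, and for $T>H$ we have
\begin{equation}\label{YtoM}
\#\{s: Y_\Gamma(s)=0,\ \Rea s\ge\sigma,\ |\Ima s-T|\le H\}\le(n+|\sigma|)\,M_X(\sigma,T,H).
\end{equation}
Zeros are always counted with multiplicity.

\subsection{Weighted composition operators}\label{sec:wco}
Let $B,B'\subseteq\CC^N$ be balls, let $\psi\colon B\to B'$ be holomorphic with image in a fixed compact subset of $B'$, and let $g$ be bounded and holomorphic on $B$. The operator $f\mapsto g\cdot f\circ\psi$ between the Bergman spaces has singular values
\[
\mu_j\le C\|g\|_\infty\exp(-cj^{1/N}).
\]
If $B=B'$, then $\psi$ has a unique fixed point $v$, and the trace equals $g(v)/\det(1-D\psi(v))$. See \cite{Ru,BJ}. By Weyl's inequality, a fixed finite matrix $\mc K$ of finite sums of such operators, with weights bounded by $e^R$, $R\ge1$, satisfies $\log|\det(1-\mc K)|\le CR^{N+1}$.

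\subsection{A smoothed version of Littlewood's lemma}
Fix a smooth function $\chi_0\colon\RR\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For large $T$ set
\[
D:=\log^2T,\qquad H:=\log^3T,\qquad \phi(t):=e^{-t^2/D^2}\chi_0(t/H).
\]

\begin{lem}\label{lem:Littlewood}
Fix $\sigma_0<\sigma_1$. Let $f$ be holomorphic on $\{|\Ima s-T|\le3H\}$. Suppose that $\log|f|\le T^{O(1)}$ on each fixed range of $\Rea s$, and that $\log|f|=O(1)$ for $\Rea s\ge\sigma_1$. Then for $\sigma\in[\sigma_0,\sigma_1]$ and $T'=T+O(1)$ we have
\[
\int\phi(t-T')\log|f(\sigma+it)|\,dt=(2\pi+o(1))\sum_{\substack{f(s)=0\\ \Rea s>\sigma}}(\Rea s-\sigma)\,\phi(\Ima s-T')+O(D).
\]
\end{lem}

\begin{proof}
Write $s=\sigma+iT'+u+iv$. The function
\[
g(s):=\Rea\int_0^{u+iv}e^{\xi^2/D^2}d\xi=\int_0^ue^{(a^2-v^2)/D^2}\cos\frac{2av}{D^2}\,da
\]
is harmonic, and it equals $(1+o(1))ue^{-v^2/D^2}$ for bounded $u\ge0$ and $|v|\le2H$. Multiply $g$ by $\chi_0(v/H)$ and by a smooth function of $\Rea s$ which is $1$ up to $\sigma_1$ and $0$ beyond $\sigma_1+1$. Extend the product by zero to $u<0$, and call the result $G$. Then $\Delta G$ is the sum of the measure $\phi(v)\,dv$ on $\{u=0\}$ and of a function. This function is $O(e^{-v^2/D^2})$ for $\sigma_1\le\Rea s\le\sigma_1+1$, and $O(e^{-\log^2T})$ elsewhere. The sub-mean value inequality on disks centered on $\Rea s=\sigma_1$ shows that $\log|f|$ has $L^1$-norm $T^{O(1)}$ on the support of $G$. Now pair $\Delta G$ with $\log|f|$.
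\end{proof}

\subsection{Further notation}
The group $\Gamma_0$ and the integer $k$ are fixed throughout. The construction involves a large constant $\lambda_0$. In Sections~\ref{sec:groups} and~\ref{sec:lengths}, the constants $c,C$ and those implied by $O$ and $\ll$ do not depend on $\lambda_0$. Those implied by $O_*$ may depend on it.

\section{The groups and their twisted zeta functions}\label{sec:groups}

\subsection{The new generator}
Let $e_0,\dots,e_{N-1}$ be the standard basis of $\RR^N$, and let $\pi$ be the orthogonal projection onto $e_0^\perp$. The \emph{return series} of $R\in \mathrm O(N)$ is
\[
r(\xi):=\sum_{j\ge1}e_0^*\big(R(\pi R)^{j-1}e_0\big)\,\xi^j .
\]
The shift $S_\pm$, given by $e_j\mapsto e_{j+1}$ for $j<N-1$ and $e_{N-1}\mapsto\pm e_0$, has return series $\pm\xi^N$. For
\[
R=\exp\Big(\sum_{j=1}^{N-1}y_j(e_0\otimes e_j^*-e_j\otimes e_0^*)\Big)S_\pm
\]
and $j<N$, the $j$-th coefficient is $y_j+O(|y|^2)$. By the inverse function theorem we may therefore prescribe small values for the first $N-1$ coefficients. The matrix $R$ depends holomorphically on these values and is real if they are real.

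Let
\[
V:=\RR o\oplus\RR^{k+2}\oplus(W_0\otimes\RR^{k+3}),
\]
a Minkowski space of dimension $(d+1)(k+3)=n-1$. We identify $W_0$ with $W_0\otimes e_0$, and let $\Gamma_0$ act trivially on the orthogonal complement of $W$. From now on $e_0,e_1$ denote the basis vectors of the summand $\RR^{k+2}$. Let $P$ and $P_o$ be the orthogonal projections onto $W$ and $\RR o$, and let $P':=1-P$.

The parameter $x=(\tau,h,z)$ ranges over
\[
\mc U_0:=\{x\in\CC^3: |\tau|<1/10,\ |h|<r_0,\ |z|<r_0\},
\]
where $r_0$ is small in terms of $\lambda_0$. Set $\lambda:=\lambda_0e^\tau$ and
\[
q(\xi):=\lambda\big(1+h\lambda\xi+z(\lambda\xi)^{k-1}-z(\lambda\xi)^{k+1}\big).
\]
Choose $R_1$ of size $k+2$ near $S_-$, and $R_2$ of size $k+3$ near $S_+$, with return series
\begin{equation}\label{returns}
r_1\equiv\frac{\lambda-q}{1-\lambda q}\mod\xi^{k+2},\qquad r_2\equiv z(\lambda\xi)^k\mod\xi^{k+3}.
\end{equation}
For $h=z=0$ we have $R_1=S_-$ and $R_2=S_+$. We take $r_0$ so small that $R_1,R_2$ stay within $1/\lambda_0$ of these matrices. Let $L$ be the boost
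\[
Lo=\lambda o+\sqrt{\lambda^2-1}\,e_0,\qquad Le_0=\sqrt{\lambda^2-1}\,o+\lambda e_0,
\]
extended by the identity, and define
\[
b=b(x):=\big(1\oplus R_1\oplus(1\otimes R_2)\big)L .
\]
Since $k$ is even, $b(x)\in\SO_0(V)$ for real $x$. For real $p=(x,\theta)$ we let $b_p\in\SO_0(n,1)$ act on $V\oplus\RR^2$ by $b(x)$ on $V$ and by the rotation through $\theta$ on $\RR^2$.

The choice \eqref{returns} prescribes the operators
\[
a_j:=P\wh b\,(P'\wh b)^{j-1}P\quad\text{on $W$},\qquad\text{where }\wh b:=b/\lambda .
\]

\begin{lem}\label{lem:moments}
If $\lambda_0$ is large, then there is a complex ball $\mc U\subseteq\frac12\mc U_0$ centered at $0$ on which the following holds.
\begin{enumerate}[{\rm (i)}]
\item We have $a_1=P_o$, $a_2=hP_o$, $a_k=zP$ and $a_{k+2}=-zP_o$. The other $a_j$ with $j\le k+2$ vanish.
\item The norms of $(P'\wh b)^j$, $(\wh bP')^j$, $a_j$ and of the first derivatives of $a_j$ are $O_*(4^{-j})$.
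\item With $c_0:=(k+1)\lambda_0^{-k-1}$ we have
\[
\|\partial_\tau a_{k+3}-c_0P_o\|+\sum_{j>k+3}2^j\|\partial_\tau a_j\|\ll c_0/\lambda_0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $E(\xi):=\sum_{j\ge1}e_0^*\big((P'b)^jo\big)\xi^j$. Splitting according to the previous visit to $e_0$ gives $E=r_1\cdot(\sqrt{\lambda^2-1}+\lambda E)$. The returns to $o$ have generating series $\xi(\lambda+\sqrt{\lambda^2-1}\,E)$. Thus
\[
\sum_{j\ge1}a_j(\lambda\xi)^j=\xi\,\frac{\lambda-r_1}{1-\lambda r_1}\,P_o+r_2\,(P-P_o).
\]
The map $r\mapsto(\lambda-r)/(1-\lambda r)$ is an involution, so \eqref{returns} gives (i).

For $h=z=0$ the spectral radius of $P'\wh bP'$ is $|\lambda|^{-1+1/(k+2)}$. Continuity and Cauchy's estimates give (ii). Again for $h=z=0$, the generating series equals
\[
\Big(\lambda\xi-\frac{(\lambda^2-1)\xi^{k+3}}{1+\lambda\xi^{k+2}}\Big)P_o+\xi^{k+3}(P-P_o).
\]
Hence $a_{k+3}=-\lambda^{-k-1}P_o+\lambda^{-k-3}P$. The only further nonzero terms are
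\[
a_{i(k+2)+1}=(-1)^i(1-\lambda^{-2})\lambda^{-i(k+1)}P_o,\qquad i\ge2 .
\]
This proves (iii) at $x=0$. By (ii) and continuity it holds near $0$.
\end{proof}

\subsection{Coding}\label{sec:coding}
Set
\[
v_+:=o+e_1,\quad v_-:=o-e_0,\quad \varphi_+:=o^*+e_0^*,\quad\varphi_-:=o^*-e_1^* .
\]
On $\mc U_0$ we have
\begin{equation}\label{rankone}
b^{\pm1}=\lambda\,v_\pm\otimes\varphi_\pm+O(1),\qquad\|\Lambda^2b^{\pm1}\|\ll\lambda_0 .
\end{equation}
Moreover, $\varphi_\pm(wv_\pm)=\br w$ and $\varphi_\pm(wv_\mp)=\br w-1$ for $w\in\Gamma_0$.

A \emph{letter} is a pair $\mathfrak a=(\kappa,w)\in\{\pm1\}\times\Gamma_0$. It stands for $b^\kappa w$. It may be followed by a letter of sign $\kappa'$ unless $w=1$ and $\kappa'=-\kappa$. All words and sequences are assumed to obey this rule. The conjugacy classes of $\Gamma_0*\Z$ which do not meet $\Gamma_0$ correspond bijectively to the cyclic words $\gamma=(\kappa_j,w_j)_{j\in\Z/m}$. We set $\deg\gamma:=\sum\kappa_j$, which defines a homomorphism $\Gamma_0*\Z\to\Z$.

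Let $B_\pm$ be complex balls of a small fixed radius around $v_\pm$ in the affine chart $\{o^*=1\}$. If $\mathfrak a=(\kappa,w)$ may be followed by the sign $\kappa'$, then $\Rea\varphi_\kappa(wv)\gg\br w$ for $v\in B_{\kappa'}$, by \eqref{gap}. For large $\lambda_0$ we can thus define on $B_{\kappa'}$ the maps
\[
\psi_{\mathfrak a}(v):=\frac{b^\kappa wv}{o^*(b^\kappa wv)},\qquad\rho_{\mathfrak a}(v):=\log\lambda_0+\tau+\Log o^*(\lambda^{-1}b^\kappa wv).
\]
The derivative of $v\mapsto gv/o^*(gv)$ is $O(\|\Lambda^2g\|/|o^*(gv)|^2)$. Hence \eqref{rankone} gives
\begin{equation}\label{contract}
\begin{gathered}
\psi_{\mathfrak a}=v_\kappa+O(\lambda_0^{-1}),\qquad\|D\psi_{\mathfrak a}\|\ll(\lambda_0\br w)^{-1},\\
\rho_{\mathfrak a}=\log(\lambda_0\br w)+O(1),\qquad\|D\rho_{\mathfrak a}\|\ll1 .
\end{gathered}
\end{equation}
We assume that $\lambda_0$ is so large that $\|D\psi_{\mathfrak a}\|\le(2\br w)^{-1}$ and $\Rea\rho_{\mathfrak a}\ge\log(2\br w)$.

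Let $S$ be the shift on infinite sequences $\omega=(\omega_0,\omega_1,\dots)$ of letters. By \eqref{contract} there are unique points $v(\omega)$ in the ball given by the sign of $\omega_0$ such that $v(\omega)=\psi_{\omega_0}(v(S\omega))$. They are holomorphic in $x$. Put $\rho(\omega):=\rho_{\omega_0}(v(S\omega))$. If $\omega$ is the periodic sequence of a cyclic word $\gamma$ with $m$ letters, we set
\[
\ell_\gamma(x):=\sum_{j=0}^{m-1}\rho(S^j\omega).
\]
For real $x$ this is the translation length of $\gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Every element of $\Gamma_0*\Z$ has a unique normal form $w\,b^{\kappa_1}w_1\cdots b^{\kappa_m}w_m$. Let $x$ be real. Applying the corresponding matrix to $v_{\kappa_m}$ and using \eqref{contract}, we see that its norm is at least $c\br w\prod_j(c\lambda_0\br{w_j})$. For large $\lambda_0$ the orbit map is therefore a quasi-isometric embedding, and the action of the torsion-free group $\Gamma_0*\Z$ is faithful. The Poincar\'e series converges at $s=\delta_0+\eps$ as soon as $2\sum_{w}(c\lambda_0\br w)^{-s}<1$. By \eqref{count} this also holds for large $\lambda_0$. The rotation of $\RR^2$ does not affect the orbit of $o$.
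\end{proof}

\subsection{The twisted zeta function}
For real $p=(x,\theta)$ let $Y(s;p)$ be the function \eqref{defY} for the group $\langle\Gamma_0,b(x)\rangle\subseteq\SO_0(V)$ and the character $e^{i\theta\deg}$. Expanding the factor of $\det(1-e^{-\ell_\gamma}O_\gamma)^{-1}$ which belongs to $\RR^2$ gives
\begin{equation}\label{untwist}
Y_{\Gamma_p}(s)=\prod_{j,j'\ge0}Y\big(s+j+j';x,(j-j')\theta\big).
\end{equation}
For $p\in\mc U_0\times\CC$ and $\Rea s>\delta_0$ we define the transfer operator
\[
\mc L_{s,p}f(v):=\sum_{\mathfrak a=(\kappa,w)}e^{i\kappa\theta-s\rho_{\mathfrak a}(v)}f(\psi_{\mathfrak a}(v)),\qquad v\in B_{\kappa'},
\]
where the sum is over the letters which may be followed by $\kappa'$. By \eqref{count} and \eqref{contract}, it is of trace class on the Bergman space of $B_+\sqcup B_-$. Let $Y_0$ be the function \eqref{defY} for $\Gamma_0\subseteq\SO_0(V)$ and the trivial character. The trace formula of Section~\ref{sec:wco} shows that for real $p$,
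\begin{equation}\label{Ydet}
Y(s;p)=Y_0(s)\det(1-\mc L_{s,p}).
\end{equation}
For complex $p$ we take \eqref{Ydet} as the definition of $Y$.

\begin{prop}\label{prop:growth}
The function $Y$ extends holomorphically to $\{\Ima s>0\}\times\mc U_0\times\CC$. For $\Rea s$ in a fixed bounded range, $T/2\le\Ima s\le2T$, $|\theta|\le T$ and $T$ large, we have $\log|Y(s;p)|\le T^{O(1)}$.
\end{prop}

\begin{proof}
We continue the sum over $\Gamma_0$ by means of an automaton, as is done for Poincar\'e series in \cite{PS}. By \cite{Ca} there is a finite directed graph, labelled by generators of $\Gamma_0$, whose paths from an initial vertex spell exactly one geodesic word for each element. We may assume that all vertices can be reached. We identify paths with the elements they spell. By the Morse lemma, $\br{uu'}\gg\br u\br{u'}$ whenever $uu'$ is a path.

For each path $u$ of length $M$ let $D_u$ be the complex ball of radius $r$ around $uo/\br u$ in $\{o^*=1\}$. We can choose $r$ small, independently of $M$, such that
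\[
\Rea o^*(uv)\gg\br u,\qquad\Rea\varphi_\pm(uv)\gg\br u
\]
whenever $uu'$ is a path and $v\in D_{u'}$. The first bound also holds for $v\in B_\pm$. Further, $uv$ is a multiple of $uo$ up to an error $O(1)$. So if $M$ is large and $u$ has length $M$, then $u$ maps $D_{u'}$ and $B_\pm$ projectively into a compact subset of $D_u$. If $u$ is shorter, then $b^\kappa u$ maps $D_{u'}$ into a compact subset of $B_\kappa$, by \eqref{rankone}.

Write each $w\in\Gamma_0$ as a path $u_0u_1\cdots u_j$ from the initial vertex, where $u_0$ has length less than $M$ and the other pieces have length $M$. For large real $s$ this gives
\[
\mc L_{s,p}=\mc A+\mc B(1-\mc M)^{-1}\mc C .
\]
Here $\mc A$ collects the terms with $j=0$. The operators $\mc B$, $\mc M$, $\mc C$ compose with $u_j$, with the intermediate pieces, and with $b^\kappa u_0$, respectively. All four are finite matrices of finite sums of operators as in Section~\ref{sec:wco}. They are entire in $s$, and $\mc M$ does not depend on $p$. Therefore
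\[
Y(s;p)=\frac{Y_0(s)}{\det(1-\mc M)}\,\det\left(1-\begin{pmatrix}\mc A&\mc B\\ \mc C&\mc M\end{pmatrix}\right).
\]
The last determinant is holomorphic in $(s,p)$, and the logarithm of its modulus is at most $O_*((1+|s|+|\theta|)^{n})$. The quotient in front of it depends only on $s$.

Let $s_*$ be a pole of this quotient with $\Ima s_*>0$, and let $x$ be real. The order of $Y(\,\cdot\,;x,\theta)$ at $s_*$ is finite for every $\theta\in\RR/2\pi\Z$, and it equals its minimum $\nu$ for all but finitely many $\theta$. By the factorization formula for cyclic covers (compare \cite{VZ}), the product $\prod_{j=1}^NY(s;x,2\pi j/N)$ is the function $Y_{\Gamma'}(s)$ of the subgroup $\Gamma'=\{\deg\equiv0\bmod N\}$. It has no pole at $s_*$. Hence $N\nu$ is bounded below as $N\to\infty$, and so $\nu\ge0$. The Laurent coefficients of negative index at $s_*$ thus vanish for real $p$, and then for all $p$. This proves holomorphy.

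Finally, $Z_{\Gamma_0}$ and $\det(1-\mc M)$ are of finite order. By the minimum modulus theorem, each $s$ in the stated range is the center of a circle of radius at most $1$ on which the quotient is at most $\exp(T^{O(1)})$. The maximum principle gives the bound.
\end{proof}

\section{Variation of the lengths}\label{sec:lengths}

For a cyclic word $\gamma=(\kappa_j,w_j)_{j\in\Z/m}$ we set
\[
\wh\ell_\gamma:=\ell_\gamma-\tau\deg\gamma,\qquad\beta_j:=\br{w_j}^{-1},
\]
and we define the nonnegative sums
\[
\Sigma_h:=\sum_j\beta_j,\qquad\Sigma_z:=\sum_j\beta_j\cdots\beta_{j+k}\big(\br{w_jw_{j+k}}-1\big),\qquad\Sigma_\tau:=\sum_j\beta_j\cdots\beta_{j+k+1}.
\]
Note that $\Sigma_z=0$ if and only if \eqref{rule} holds. We call $\gamma$ \emph{positive} if all $\kappa_j$ equal $1$.

\begin{lem}\label{lem:positive}
For positive $\gamma$ and $x\in\mc U$ we have
\begin{align*}
\partial_h\wh\ell_\gamma&=\big(1+O(\lambda_0^{-1})\big)\Sigma_h+O_*(\Sigma_\tau),\\
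\partial_z\wh\ell_\gamma&=\big(1+O(\lambda_0^{-1})\big)\Sigma_z+O_*(\Sigma_\tau),\\
\partial_\tau\wh\ell_\gamma&=\big(1+O(\lambda_0^{-1})\big)c_0\Sigma_\tau .
\end{align*}
\end{lem}

\begin{proof}
Extend $(w_j)$ periodically to $j\in\Z$. The periodic points from Section~\ref{sec:coding} give vectors $y_j$ with $y_{j-1}=\wh bw_jy_j$. The same contraction argument for the transposed matrices gives projectively periodic covectors $f_j$ with $f_{j+1}=f_jw_j\wh b$. By \eqref{rankone} there are scalars $U_j,U_j^*$ such that
\[
y_j=U_j\big(v_++O(\lambda_0^{-1})\big),\qquad f_j=U_j^*\big(\varphi_++O(\lambda_0^{-1})\big),
\]
and both $U_{j-1}/U_j$ and $U^*_{j+1}/U^*_j$ equal $\br{w_j}(1+O(\lambda_0^{-1}))$. The number $f_jw_jy_j$ is nonzero and independent of $j$. We normalize it to be $1$. Then
\begin{equation}\label{UU}
U_j^*U_{j+i}=\beta_j\cdots\beta_{j+i}\big(1+O(\lambda_0^{-1})\big)^{i+1}.
\end{equation}

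Let $\bar y_j:=Py_j$ and $\bar f_j:=f_jP$. Since $w_j=w_jP+P'$, iteration of the two recursions gives
\begin{equation}\label{expand}
w_jy_j=\sum_{i\ge0}(P'\wh b)^iw_{j+i}\bar y_{j+i},\qquad f_jw_j=\sum_{i\ge0}\bar f_{j-i}w_{j-i}(\wh bP')^i .
\end{equation}
These series converge by Lemma~\ref{lem:moments}(ii). The vector $y_0$ and the covector $f_0w_0$ are eigenvectors of $\wh bw_1\cdots\wh bw_m$ with eigenvalue $\lambda_0^{-m}\exp\wh\ell_\gamma$. So for each partial derivative $\partial$, first order perturbation theory and \eqref{expand} yield
\begin{equation}\label{variation}
\partial\wh\ell_\gamma=\sum_{j\in\Z/m}f_jw_j(\partial\wh b)w_{j+1}y_{j+1}=\sum_{j\in\Z/m}\sum_{i\ge1}\bar f_jw_j(\partial a_i)w_{j+i}\bar y_{j+i}.
\end{equation}
By \eqref{UU}, every operator $K$ on $W$ satisfies
\[
|\bar f_jw_jKw_{j+i}\bar y_{j+i}|\ll2^i\|K\|\,\beta_{j+1}\cdots\beta_{j+i-1}.
\]
For $K=P_o$ and $i\le k+3$, the expression inside the modulus equals
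\[
\big(1+O(\lambda_0^{-1})\big)\beta_{j+1}\cdots\beta_{j+i-1}.
\]
Together with Lemma~\ref{lem:moments}, this proves the formulas for $\partial_h$ and $\partial_\tau$. It also shows that the terms with $i\ge k+3$ contribute $O_*(\Sigma_\tau)$ to $\partial_z\wh\ell_\gamma$.

It remains to treat the terms $i=k$ and $i=k+2$ for $\partial_z$. Their sum is
\begin{equation}\label{pair}
\sum_j\Big(\bar f_jw_jw_{j+k}\bar y_{j+k}-\bar f_{j-1}w_{j-1}P_ow_{j+k+1}\bar y_{j+k+1}\Big).
\end{equation}
From \eqref{expand} we get $\bar y_j=\sum_{i\ge1}a_iw_{j+i}\bar y_{j+i}$ and $\bar f_j=\sum_{i\ge1}\bar f_{j-i}w_{j-i}a_i$. Since $a_1=P_o$, it follows that
\[
P_ow_{j+1}\bar y_{j+1}=\bar y_j+O_*(\beta_{j+1}|U_j|),\qquad\bar f_{j-1}w_{j-1}P_o=\bar f_j+O_*(\beta_{j-1}|U_j^*|).
\]
As $P_o^2=P_o$, the sum \eqref{pair} therefore equals
\[
\sum_j\bar f_j(w_jw_{j+k}-1)\bar y_{j+k}+O_*(\Sigma_\tau).
\]
By \eqref{gap} we have $\|w-1\|\ll\br w-1$ for all $w\in\Gamma_0$. Hence the $j$-th term is $U_j^*U_{j+k}(\br{w_jw_{j+k}}-1)(1+O(\lambda_0^{-1}))$, and \eqref{UU} completes the proof.
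\end{proof}

We now combine the three derivatives. For $Q>1$ let
\[
\mc D:=Q^{k+2}\partial_\tau+Q\,\partial_h+Q^{k+3/2}\partial_z .
\]
For a sequence $\omega=(\kappa_j,w_j)_{j\ge0}$ let
\[
\Psi(\omega):=Q\beta_0+Q^{k+3/2}\beta_0\cdots\beta_k\big(\br{w_0w_k}-1\big)+Q\,\mathbf 1_{\kappa_0=-1}.
\]
Then $\Psi$ depends only on the first $k+1$ letters, and $0\le\Psi\ll Q^{k+3/2}$.

\begin{prop}\label{prop:damping}
Let $\lambda_0$ be large, and let $Q$ be large in terms of $\lambda_0$. Then for all $x\in\mc U$ and every cyclic word $\gamma$ with $m$ letters and periodic sequence $\omega$ we have
\[
\Rea\mc D\wh\ell_\gamma\ge\frac12\sum_{j=0}^{m-1}\Psi(S^j\omega).
\]
If $\gamma$ is positive and satisfies \eqref{rule}, and $\br{w_j}\ge Q$ for all $j$, then $\mc D\wh\ell_\gamma=O_*(m)$.
\end{prop}

\begin{proof}
For positive words both claims follow from Lemma~\ref{lem:positive}, because $c_0Q^{k+2}\Sigma_\tau$ absorbs the errors $O_*(Q^{k+3/2}\Sigma_\tau)$.

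Suppose that $\gamma$ has $r\ge1$ negative letters. Put $\tilde\rho:=\rho-\log\lambda_0-\tau$, so that
\[
\mc D\wh\ell_\gamma=2rQ^{k+2}+\sum_j\mc D\tilde\rho(S^j\omega).
\]
On $\mc U_0$ we have $\tilde\rho(\omega)=\log\varphi_{\kappa_0}(w_0v_{\kappa_1})+O(\lambda_0^{-1})$, and the main term does not depend on $x$. If two sequences share their first $i\ge2$ letters, then their values of $\tilde\rho$ differ by at most $(C/\lambda_0)^{i-1}$, by \eqref{contract}. For large $Q$, Cauchy's estimates on $\mc U$ thus give $\mc D\tilde\rho\ll Q^{k+2}/\lambda_0$, and the bound $O(Q^{k+2}(C/\lambda_0)^{i-1})$ for the corresponding differences of $\mc D\tilde\rho$.

The positive letters of $\gamma$ form at most $r$ maximal strings. Closing up each string gives positive cyclic words $\gamma_l$, and by the preceding estimates
\[
\mc D\wh\ell_\gamma=\sum_l\mc D\wh\ell_{\gamma_l}+\big(2+O(\lambda_0^{-1})\big)rQ^{k+2}.
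\]
The terms $\Psi(S^j\omega)$ whose $k+1$ letters are all positive also occur in the lower bounds for the $\gamma_l$. There are at most $(k+1)r$ other terms, and each of them is $O(Q^{k+3/2})$. This proves the claim.
\end{proof}

From now on $\lambda_0$ is fixed. We let $U\subseteq\RR^3$ be a ball centered at $0$ such that $3U\subseteq\mc U$.

\section{Zeros at complex parameters}\label{sec:zeros}

Let $A$ be a large constant, to be chosen in terms of $k$ and $\delta_0$. Implied constants may now depend on $\lambda_0$ and $A$. The exponents $B,B',B''$ below depend only on $k$ and $\delta_0$. For large $T$ we define $Q$ by
\[
Q^{k+2}=T/\log^4T,
\]
and we set
\[
\mathbf u:=\Big(\frac{Q^{k+2}}T,\ \frac QT,\ \frac{Q^{k+3/2}}T,\ Q^{k+2}+A\log Q\Big)\in\RR^4 .
\]
For $p_0\in2U\times\RR$ we consider the parameters
\[
p(\zeta):=p_0-i\zeta\mathbf u,\qquad\zeta\in\Omega:=\{0\le\Rea\zeta\le2,\ |\Ima\zeta|\le\log^2T\}.
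\]
They lie in $\mc U\times\CC$, and they are real for $\Rea\zeta=0$. After reducing the last coordinate of $p_0$ modulo $2\pi$, they satisfy $|\theta|\le T$. All estimates below are uniform in $p_0$.

\subsection{Weights of closed geodesics}
Let $p=p(\zeta)$, $y=\Rea\zeta$ and $t=\Ima s$, where $|t-T|\le3H$. The function $\wh\ell_\gamma$ is real at real parameters, and $(t/T-1)Q^{k+2}=o(1)$. Integration along the horizontal segment from $i\Ima\zeta$ to $\zeta$ therefore gives
\begin{multline}\label{weight}
\Rea\big(i\theta\deg\gamma-s\ell_\gamma\big)\\
=-\Rea s\,\Rea\ell_\gamma+\big(yA\log Q+o(1)\big)\deg\gamma-\frac tT\int_0^y\Rea\mc D\wh\ell_\gamma\,dy' .
\end{multline}
For $\Rea s\ge0$, Proposition~\ref{prop:damping} turns this into
\begin{equation}\label{weightbound}
\big|e^{i\theta\deg\gamma-s\ell_\gamma}\big|\le\prod_{j=0}^{m-1}e\,Q^{yA}\,(2\br{w_j})^{-\Rea s}\,e^{-y\Psi(S^j\omega)/3}.
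\end{equation}

\begin{lem}\label{lem:right}
There exists $A_1>A$ such that $\log|Y(s;p(\zeta))|=O(1)$ for $\zeta\in\Omega$, $\Rea s\ge A_1$ and $|\Ima s-T|\le3H$.
\end{lem}

\begin{proof}
The function $u^Ae^{-u/3}$ is bounded for $u>0$. Taking $u=Q\beta_j$, we see that the $j$-th factor in \eqref{weightbound} is $O(2^{-\Rea s}\br{w_j}^{2A-\Rea s})$. For large $A_1$ the sum of this bound over all letters is at most $1/2$. Hence the trace of $\mc L_{s,p}^m$ is $O(2^{-m})$, and the claim follows from \eqref{Ydet}.
\end{proof}

\subsection{Isolated periodic orbits}

\begin{prop}\label{prop:zeros}
If $A$ is large enough, then for all large $T$ the function $Y(\,\cdot\,;p(1))$ has $\gg Q^{k\delta_0}$ zeros in the disk $|s-s_0|\le1/4$, where $s_0:=A+iT$.
\end{prop}

\begin{proof}
Throughout let $p=p(1)$ and $|s-s_0|\le1/4$. Set $\vartheta:=1/(4k+4)$. We call a letter $(\kappa,w)$ \emph{regular} if
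\[
\kappa=1\quad\text{and}\quad Q^{1-\vartheta}\le\br w\le Q^{1+\vartheta}.
\]
A word of $k+1$ letters is \emph{regular} if its letters are regular and $w_0w_k=1$. An infinite sequence is \emph{regular} if all its subwords of $k+1$ consecutive letters are regular. A regular sequence has period $2k$ and is determined by its first $k$ letters. These can be any regular letters, because $\br{w^{-1}}=\br w$.

\emph{Step 1: A homotopy.} For $0\le u\le1$ we define an operator $\mc K_{s,u}$ on families $f=(f_{\mathfrak a_1\dots\mathfrak a_k;\kappa})$ of holomorphic functions on $B_\kappa$. The index runs over the words of $k$ letters and the signs $\kappa$ which may follow them. We set
\[
(\mc K_{s,u}f)_{\mathfrak a_1\dots\mathfrak a_k;\kappa}(v):=\sum_{\mathfrak a_0}c_u\,e^{i\kappa_0\theta-s\rho_{\mathfrak a_0}(\psi_{\mathfrak a_1}\cdots\psi_{\mathfrak a_k}v)}\,f_{\mathfrak a_0\dots\mathfrak a_{k-1};\kappa_k}(\psi_{\mathfrak a_k}v),
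\]
where $c_u=1$ if $\mathfrak a_0\dots\mathfrak a_k$ is regular, and $c_u=u$ otherwise.

Let $a:=\delta_0+1$ and assume that $A\ge(k+1)a+1$. We use the Hilbert sum of the Bergman spaces in which the norm of each component is multiplied by $\prod_{j=1}^k\br{w_j}^{-(k+1-j)a}$. The block belonging to $\mathfrak a_0\dots\mathfrak a_k$ then has trace norm at most $C_T\prod_{j=0}^k\br{w_j}^{-a}$. So $\mc K_{s,u}$ is of trace class, and
\[
d(s,u):=\det(1-\mc K_{s,u})
\]
is holomorphic in $s$ and continuous in $(s,u)$. Comparing traces of powers gives $d(s,1)=\det(1-\mc L_{s,p})$. In the same way, $d(s,0)$ is a finite product over the primitive cyclic words $\gamma$ of the regular sequences. The factor of $\gamma$ is
\[
\prod_\mu\big(1-\mu\,e^{i\theta\deg\gamma-s\ell_\gamma}\big),
\]
where $\mu$ runs over the monomials, including $1$, in the eigenvalues of the derivative at the fixed point.

By \eqref{count}, for a suitable constant $C_0$ there are $\gg Q^{k\delta_0}$ such words with $Q\le\br{w_j}\le C_0Q$ for all $j$. For each of them we have $\ell_\gamma=\deg\gamma\cdot\log Q+O(1)$. By \eqref{weight} and the second part of Proposition~\ref{prop:damping}, we also have $\Rea(i\theta\deg\gamma-s_0\ell_\gamma)=O(1)$. Its factor therefore vanishes at a point $s_0+O(1/\log Q)$. Thus $d(\,\cdot\,,0)$ has $\gg Q^{k\delta_0}$ zeros in $|s-s_0|<1/8$.

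For a regular sequence $\omega$ put
\[
\nu_\omega(s):=\exp\Big(2ki\theta-s\sum_{j<2k}\rho(S^j\omega)\Big).
\]
There are $O(Q^{2k\delta_0})$ regular sequences, and each equation $\nu_\omega=1$ has $O(\log Q)$ solutions within distance $1$ of $s_0$. Hence there is a circle $\mc S$ around $s_0$, of radius between $1/8$ and $1/4$, on which
\begin{equation}\label{circle}
|1-\nu_\omega(s)|\ge Q^{-2k\delta_0-1}\qquad\text{for all regular $\omega$.}
\end{equation}
By the argument principle and \eqref{Ydet}, it suffices to show that $d(s,u)\ne0$ for $s\in\mc S$ and $0\le u\le1$.

\emph{Step 2: A sub-action.} We convert \eqref{weightbound} into a bound for single steps. Let $g_s(\omega):=e^{i\kappa_0\theta-s\rho(\omega)}$ and
\[
\Phi(\omega):=\log|g_{s_0}(\omega)|+A\log(\br{w_0}/Q)+\tfrac13\Psi(\omega)-1 .
\]
For fixed $T$ this function is bounded. If $\omega,\omega'$ share $i>k$ initial letters, then $|\Phi(\omega)-\Phi(\omega')|\ll T2^{-i}$. By \eqref{weightbound}, the sum of $\Phi$ over any periodic orbit is nonpositive. Every finite word becomes a cyclic word after appending at most one letter. Consequently
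\[
\chi(\omega):=\sup\Big\{\sum_{j<m}\Phi(S^j\omega'):m\ge0,\ S^m\omega'=\omega\Big\}
\]
is nonnegative and bounded for fixed $T$. By definition, $\chi(S\omega)\ge\chi(\omega)+\Phi(\omega)$. Since $|g_s/g_{s_0}|\ll\br{w_0}^{1/4}$, we obtain
\begin{equation}\label{step}
|g_s(\omega)|\,e^{\chi(\omega)-\chi(S\omega)}\ll\br{w_0}^{1/4}(Q/\br{w_0})^Ae^{-\Psi(\omega)/3}.
\end{equation}
If $\omega$ and $\omega'$ share their first $k$ letters, then they admit the same prefixes, and these produce the same values of $\Psi$. By \eqref{contract} we then have
\begin{equation}\label{distortion}
|\chi(\omega)-\chi(\omega')|\ll T\,\|v(\omega)-v(\omega')\| .
\end{equation}

Fix $S\omega$, and sum the right hand side of \eqref{step} over the first letter $\omega_0$. By \eqref{count} the sum is $O(Q^B)$, where $B:=2\delta_0+1$. We call $\omega_0$ \emph{faulty} if it is not regular, or if $\omega_0,\dots,\omega_k$ are regular letters but $w_0w_k\ne1$. We claim that
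\begin{equation}\label{faulty}
\text{the faulty letters contribute } O(Q^{B-A\vartheta}).
\end{equation}
For the letters with $\br{w_0}>Q^{1+\vartheta}$ this follows from \eqref{count}. For the other irregular letters we have $\Psi\ge Q^\vartheta$. In the remaining case, \eqref{gap} gives
\[
\Psi\gg Q^{k+3/2-(k+1)(1+\vartheta)}=Q^{1/4}.
\]
So the last two kinds of letters contribute less than any power of $Q$.

\emph{Step 3: No eigenfunctions on the circle.} Suppose that $s\in\mc S$ and $\mc K_{s,u}f=f$. The identity $f=\mc K_{s,u}^kf$ and the bound $\Rea s\ge(k+1)a$ show that the components of $f$ are uniformly bounded. For a sequence $\omega$ and a displacement $\xi$ in the chart with $\|\xi\|\le T^{-2}$, set
\[
F(\omega,\xi):=e^{-\chi(\omega)}f_{\omega_0\dots\omega_{k-1};\kappa_k}\big(v(S^k\omega)+\xi\big).
\]
Let $\|F\|$ be the supremum of $|F|$, and let $\|F\|_{\rm reg}$ be the supremum restricted to regular $\omega$. The eigenvalue equation reads
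\begin{equation}\label{recursion}
F(\omega,\xi)=\sum_{\mathfrak a}c_u\,g_s(\mathfrak a\omega)\,e^{\chi(\mathfrak a\omega)-\chi(\omega)}\big(1+O(T\|\xi\|)\big)F(\mathfrak a\omega,\xi'),
\end{equation}
where $\xi'$ depends holomorphically on $\xi$ and $\|\xi'\|\le\frac12\beta_{k-1}\|\xi\|$.

Iterate \eqref{recursion} $5k$ times. By \eqref{faulty}, the terms involving a faulty letter contribute $O(Q^{5kB-A\vartheta}\|F\|)$. Every other term ends at a pair $(\omega',\xi')$ such that $\omega'$ shares its first $5k$ letters with a regular sequence $\omega^*$. By \eqref{contract},
\[
\|v(S^k\omega')-v(S^k\omega^*)\|\ll Q^{-(1-\vartheta)(4k-1)}\le Q^{-2k-5}=o(T^{-2}).
\]
Together with \eqref{distortion} this gives $|F(\omega',\xi')|\ll\|F\|_{\rm reg}$. Hence
\begin{equation}\label{first}
\|F\|\ll Q^{5kB}\big(\|F\|_{\rm reg}+Q^{-A\vartheta}\|F\|\big).
\end{equation}

Now let $\omega$ be regular, put $G:=F(\omega,\cdot)$, and iterate \eqref{recursion} $2k$ times. Exactly one term has no faulty letter, and this term returns to $\omega$. Therefore
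\[
\|G-\mc TG\|_\infty\ll Q^{2kB-A\vartheta}\|F\|,\qquad\mc TG(\xi):=\nu_\omega(s)\big(1+O(T\|\xi\|)\big)G(\xi'),
\]
where now $\|\xi'\|\le\beta_0\cdots\beta_{2k-1}\|\xi\|$. Multiplying \eqref{step} over a period gives
\[
|\nu_\omega(s)|\ll(\beta_0\cdots\beta_{2k-1})^{-1/4}\le Q^k .
\]
By the Schwarz lemma, $\mc T$ has norm at most $1/2$ on the functions vanishing at $0$. Moreover, $\mc TG(0)=\nu_\omega(s)G(0)$. We first estimate $G(0)$ by means of \eqref{circle}, and then $G-G(0)$. This gives $\|G\|_\infty\ll Q^{B'}\|G-\mc TG\|_\infty$ with $B':=2k\delta_0+k+1$. Thus
\[
\|F\|_{\rm reg}\ll Q^{B'+2kB-A\vartheta}\|F\| .
\]

Inserting this into \eqref{first} yields $\|F\|\ll Q^{B''-A\vartheta}\|F\|$ with $B'':=B'+7kB$. We choose $A>B''/\vartheta$. Then $F=0$ for large $T$. Every component of $f$ vanishes on an open set, so $f=0$. This shows that $d(s,u)\ne0$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

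We fix $A$ and $A_1$ as in Section~\ref{sec:zeros}. For $\sigma\in\RR$ let $\mc E(\sigma,T)$ be the set of those $p\in\mc P$ for which $Y(\,\cdot\,;p)$ has at most $Q^{k\delta_0}/\log T$ zeros with $\Rea s\ge\sigma$ and $|\Ima s-T|\le3H$. The number of these zeros is upper semicontinuous in $p$, so $\mc E(\sigma,T)$ is measurable.

\begin{prop}\label{prop:real}
For each $\eta>0$ there exists $\sigma$ such that $\mc E(\sigma,T)$ has normalized measure at most $\eta$ for all large $T$.
\end{prop}

\begin{proof}
Suppose that $\mc E(\sigma,T)$ has measure greater than $\eta$, where $\sigma$ will be specified in terms of $\eta$. Let $\mathfrak m$ be the harmonic measure of the rectangle $\Omega$ at $\zeta=1$. The left side has mass at least $1/3$, and the horizontal sides have mass $O(e^{-\log^2T})$. On the left side we have $p(iy)=p_0+y\mathbf u$, and the first three coordinates of $y\mathbf u$ are $o(1)$. By Fubini's theorem there exists $p_0\in2U\times\RR$ such that
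\[
E:=\{iy\in\partial\Omega:p(iy)\in\mc E(\sigma,T)\}
\]
satisfies $\mathfrak m(E)\ge\eta/24$.

Define $M>1$ by $M^{\mathfrak m(E)}=A_1-A+2$. Then
\[
M\le M_0:=(A_1-A+2)^{24/\eta},
\]
and we take $\sigma:=-M_0$. Let $g$ be the outer function on $\Omega$ with $g(1)>0$ whose boundary values have modulus $M$ on $E$ and modulus $1$ elsewhere. Then $g(1)=M^{\mathfrak m(E)}$ and $|g|\le M_0$. The bounded holomorphic function $\mathfrak s:=A_1+1-g$ satisfies
\[
\mathfrak s(1)=A-1,\qquad\Rea\mathfrak s\ge\sigma,\qquad\Rea\mathfrak s\ge A_1\ \text{ almost everywhere on }\partial\Omega\smallsetminus E .
\]

By Proposition~\ref{prop:growth}, for $|t-T|\le2H$ the function $\zeta\mapsto Y(\mathfrak s(\zeta)+it;p(\zeta))$ is bounded and holomorphic in the interior of $\Omega$. We apply Jensen's inequality to it and integrate over $t$. This gives
\begin{equation}\label{Jensen}
I(1)\le\int_{\partial\Omega}I\,d\mathfrak m,\qquad I(\zeta):=\int\phi(t-T)\log\big|Y(\mathfrak s(\zeta)+it;p(\zeta))\big|\,dt .
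\end{equation}
By Proposition~\ref{prop:growth} and Lemma~\ref{lem:right}, Lemma~\ref{lem:Littlewood} applies to each function $Y(\,\cdot\,;p(\zeta))$, with $\sigma_1=A_1$. We estimate the two sides of \eqref{Jensen}, allowing constants to depend on $\eta$.
\begin{itemize}
\item The zeros from Proposition~\ref{prop:zeros} lie at distance at least $3/4$ to the right of the line $\Rea s=A-1$. Lemma~\ref{lem:Littlewood} gives $I(1)\gg Q^{k\delta_0}$.
\item The horizontal sides contribute at most $o(1)$, by Proposition~\ref{prop:growth}.
\item At the points of the vertical sides where $\Rea\mathfrak s\ge A_1$, Lemma~\ref{lem:right} gives $I=O(D)$.
\item Almost all other points of the vertical sides belong to $E$. There, Lemma~\ref{lem:Littlewood} and the definition of $\mc E(\sigma,T)$ give $I\le CQ^{k\delta_0}/\log T+CD$.
\end{itemize}
Since $D=\log^2T$ and $\delta_0>0$, these estimates contradict \eqref{Jensen} for large $T$.
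\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Apply Proposition~\ref{prop:real} with $\eta/2$ in place of $\eta$. By Proposition~\ref{prop:growth}, all factors in \eqref{untwist} are holomorphic in $\{\Ima s>0\}$, and one of them is $Y(s+1;p)$. For $p\notin\mc E(\sigma,T)$ and large $T$, the bound \eqref{YtoM} therefore gives
\[
M_{X_p}(\sigma-1,T,3\log^3T)\gg\frac{Q^{k\delta_0}}{\log T}=\frac{T^\alpha}{(\log T)^{4\alpha+1}} .
\]
This proves the first estimate, with $\sigma-1$ in place of $\sigma$.

For the second estimate choose $\asymp T/\log^3T$ points $T_j\in[T/2,3T/4]$ at mutual distances at least $7\log^3T$. By Markov's inequality, the set of those $p$ which lie in more than half of the sets $\mc E(\sigma,T_j)$ has measure at most $\eta$. For every other $p$ we add up the resonances in the remaining windows, which are disjoint. This gives
\[
N_{X_p}(\sigma-1,T)\gg\frac{T^{1+\alpha}}{(\log T)^{4\alpha+4}},
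\]
and completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We may assume that $\eps<\delta_0$. Choose $k$ such that $\delta_0-\alpha<\eps/4$, and apply Theorem~\ref{thm:main} with $\eps/4$. Fix $\eta>0$ and the corresponding $\sigma$. For each large integer $T$, the inequality
\[
N_{X_p}(\sigma,T)\ge T^{1+\delta(X_p)-3\eps/4}
\]
holds on a set of measure at least $1-\eta$. The parameters for which it holds for infinitely many $T$ then also form a set of measure at least $1-\eta$. Letting $\eta\to0$ proves the claim on $N_X$. The claim on $M_X$ follows because $N_X(\sigma,T)\le\sum_{j=1}^TM_X(\sigma,j,1)$.
\end{proof}

\end{document}
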